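# Gaussian statistics of high-lying eigenstates in long stadium billiards

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

For the wavefunctions of classically chaotic systems the guiding picture is still the one proposed by Berry (1977). On the scale of the de Broglie wavelength an eigenstate should look like a superposition of many plane waves with a common wavenumber $k$, isotropic directions and random phases. In two dimensions its amplitude should then be Gaussian, and its autocorrelation function at distance $s$ should be $J_0(ks)$. A recent review of the mathematical theory of chaotic eigenstates is Nonnenmacher (2026).

The numerical evidence is strong (McDonald and Kaufman 1988, Aurich and Steiner 1993). Li and Robnik (1994) examined states near the 200,000th of a chaotic billiard and found that the amplitude distribution and its lowest four moments agree closely with the Gaussian model. Their local autocorrelation function depended markedly on direction, and matched $J_0$ after an angular average. Srednicki and Stiernelof (1996) showed that deviations of this size are to be expected *if* the Gaussian hypothesis is granted.

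Much less has been proved. The quantum ergodicity theorem (for billiards see Gérard and Leichtnam 1993, Zelditch and Zworski 1996) controls quadratic quantities. It yields the autocorrelation function of almost all states (Bäcker and Schubert 2002), but not their amplitude distribution. Precise forms of Berry's conjecture were given by Ingremeau (2021) and Abért *et al* (2018). Gaussian limits are known in the following settings:

- special eigenfunctions of the torus and the square, which are integrable (Bourgain 2014, Ingremeau 2021, Enciso *et al* 2025);
- propagated Lagrangian states, which are not eigenfunctions (Ingremeau and Rivera 2022);
- random graphs (Backhausz and Szegedy 2019, Dembo and McKenzie 2026).

We know of no published proof for individual eigenfunctions of chaotic billiards; see the accounts in Enciso *et al* (2025) and Gass *et al* (2026).

Here we give such a proof for the Bunimovich stadium, in a limit where the length grows faster than any power of the wavenumber. For almost all individual eigenstates, all joint moments converge to those of Berry's random wave. There is no random perturbation, no average over shapes and no special choice of eigenbasis. The limit $k\to\infty$ in one *fixed* billiard is not covered.

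We use the scattering approach to quantization (Doron and Smilansky 1992) and a Markov operator of the kind studied for random billiards (Feres 2007). Replacing an energy average by an average over independent phases is an idea from quantum graphs (Barra and Gaspard 2000, Berkolaiko *et al* 2007, Berkolaiko and Winn 2010). The final central limit argument follows Kac (1959) and Bourgain (2014). The main task is to prove that an individual eigenstate of the stadium shares its weight isotropically among many plane waves.

## 2 The definition of the billiard system and the main result

The stadium $\mathcal B_L$ is the rectangle $(-1,L+1)\times(0,\pi)$ closed by two half-discs of radius $\pi/2$. Its area is $\mathcal A=\pi L+O(1)$, and its billiard flow is hyperbolic and ergodic (Bunimovich 1979). We call the part $0\le x\le L$ the *channel* and the part $x<0$ the *end* $\mathcal E$. They meet along the segment $\Gamma=\{0\}\times(0,\pi)$.

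Let $\psi_j$ be any real orthonormal basis of Dirichlet eigenfunctions, $\Delta\psi_j+k_j^2\psi_j=0$, extended by zero outside $\mathcal B_L$. Put $\Psi_j=\sqrt{\mathcal A}\,\psi_j$, and let $\langle\cdots\rangle$ denote the average over $\mathbf q\in\mathcal B_L$. We study the states with $k_j\le K$ along an arbitrary sequence of pairs $(L,K)$ such that

$$K\to\infty,\qquad \Lambda:=\frac{\log L}{\log K}\to\infty. \tag{1}$$

**Theorem 1.** *There are sets $\mathcal J\subset\{j:k_j\le K\}$, containing a proportion $1-o(1)$ of these indices, with the following property. For every $p$ and all $\mathbf X_1,\dots,\mathbf X_p\in\mathbb R^2$, uniformly in $j\in\mathcal J$,*

$$\Big\langle\prod_{i=1}^p\Psi_j(\mathbf q+\mathbf X_i/k_j)\Big\rangle\longrightarrow\sum_{\text{pairings}}\ \prod_{\{a,b\}}J_0(|\mathbf X_a-\mathbf X_b|). \tag{2}$$

*The sum runs over the pairings of $\{1,\dots,p\}$ and is zero for odd $p$. The same limit holds if $\mathbf q=(x,y)$ is averaged only over a rectangle, with $y$ in a fixed subinterval of $(0,\pi)$ and $x$ in any subinterval of $[\sqrt L,L-\sqrt L]$ of length at least $\sqrt L$.*

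The proof uses two facts about the classical motion. A ray entering $\mathcal E$ through $\Gamma$ is specified by its height $y$ and the transverse component $\pm u$ of its unit velocity, $0<u<1$. The invariant flux measure is $dy\,du$. Almost every ray is *regular*: it returns to $\Gamma$ after a path of finite length $\tau$, with finitely many transversal reflections, all at smooth points of the boundary.

Let $u'$ be the value of $u$ on return. Let $\nu_u$ be the law of $u'$ when $y$ and the sign are uniformly distributed, and put $\mathcal Pg(u)=\int g\,d\nu_u$. This operator is a contraction on $L^2(0,1)$.

**Lemma 1.** *For almost every $u$ the measure $\nu_u$ has no atoms. The functions $g-\mathcal Pg$, with $g\in C[0,1]$, are dense among the functions of mean zero in $L^2(0,1)$.*

*Proof.* Consider rays entering the half-disc with a given direction. Their signed distance $\rho$ from its centre is a non-constant affine function of the point of entry. Each ray meets the arc at least once, and each such reflection turns it by the same angle $\pm2\arccos(2|\rho|/\pi)$. The outgoing direction is therefore strictly monotone in $y$ on each of countably many intervals, which excludes atoms.

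Suppose that $\mathcal Pg=g$ with $g$ real. Since $u$ and $u'$ are both uniformly distributed, the mean of $(g(u')-g(u))^2$ is $2\|g\|^2-2(g,\mathcal Pg)=0$. So $g(u)$ defines an integral of motion of the stadium, and it is constant by ergodicity. A contraction and its adjoint have the same fixed vectors, so the range of $1-\mathcal P$ is dense in the orthogonal complement of the constants. ∎

## 3 The mode decomposition technique

We put $Q=K^{\sqrt\Lambda}$ and $d=\lfloor(\log\Lambda)/10\rfloor$. By (1),

$$d\to\infty,\qquad K^d=Q^{o(1)},\qquad Q^{d2^d}=L^{o(1)},\qquad Q\ge e^{\sqrt{\log L}}.$$

The letter $C$ denotes constants independent of $L$ and $K$.

The transverse modes of the channel are $e_n(y)=\sqrt{2/\pi}\sin ny$, $n\ge1$. A mode is *open* if $n<k$, with longitudinal wavenumber $\kappa_n=\sqrt{k^2-n^2}$. It is *closed* if $n>k$, with decay rate $\mu_n=\sqrt{n^2-k^2}$. We write $N$ for the number of open modes.

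Dirichlet–Neumann bracketing at $x=0$ and $x=L$ gives

$$\#\{j:k_j\le k\}=\frac L\pi\sum_{n<k}\kappa_n(k)+O(K^2),\qquad k\le 2K. \tag{3}$$

Thus there are asymptotically $LK^2/4$ states with $k_j\le K$. The Dirichlet heat kernel at time $K^{-2}$ is bounded by the free one, so

$$\sum_{k_j\le K}\psi_j(\mathbf q)^2\le K^2\quad\text{for all }\mathbf q. \tag{4}$$

We first remove the wavenumbers at which the $\kappa_n$ are nearly resonant. For an integer vector $m=(m_n)_{n<k}$ put $\omega_m(k)=\sum_n m_n\kappa_n(k)$ and $|m|=\sum_n|m_n|$.

**Lemma 2.** *There are disjoint intervals $I\subset[\sqrt K,K]$ of length $L^{-1/2}$, called windows, which contain all but $o(LK^2)$ of the $k_j\le K$. For $k$ in a window we have $|k^2-n^2|\ge1/Q$ for all integers $n$, and*

$$|\omega_m(k)|\ge L^{-o(1)},\qquad|\omega_m'(k)|\ge L^{-o(1)}\qquad(0<|m|\le d).$$

*Proof.* Let $m$ have $r\le d$ nonzero entries, with indices at most $K$, and relabel them $1,\dots,r$. Consider the products over all signs $\sigma\in\{\pm1\}^r$,

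$$\prod_\sigma\sum_i\sigma_im_i\kappa_i,\qquad\prod_\sigma\sum_i\sigma_im_i\prod_{i'\ne i}\kappa_{i'} .$$

Both are even in every $\kappa_i$. Hence they are polynomials in $k^2$ with integer coefficients and degree at most $d2^d$.

Neither vanishes identically. Indeed, in any sum $\sum\pm m_i\kappa_i$ or $\sum\pm m_i/\kappa_i$, exactly one term is singular at the largest threshold $k=n$ that occurs.

Divide $[\sqrt K,K]$ into intervals of length $L^{-1/2}$. Discard those on which $k^2$ comes within $1/Q$ of the square of an integer, or of a complex root of one of these polynomials. There are $Q^{o(1)}$ such points. By (3), each of them removes $O(LKQ^{-1/2}+K^2)$ states. The states below $\sqrt K$, and those in a last incomplete interval, are also negligible.

On the remaining intervals each polynomial has modulus at least $Q^{-d2^d}$, because its leading coefficient is a nonzero integer. Every factor in the two products has modulus at most $dK^d$, so every factor has modulus at least $L^{-o(1)}$. The factors with all signs positive are $\omega_m$ and $k^{-1}\omega_m'\prod_i\kappa_i$. ∎

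On a window also $|\omega_m''|\le L^{o(1)}$, and one integration by parts gives

$$\frac1{|I|}\int_Ie^{iL\omega_m(k)}\,dk=O(L^{-1/2+o(1)})\qquad(0<|m|\le d). \tag{5}$$

In this sense the phases $e^{iL\kappa_n}$ are independent and uniformly distributed as $k$ runs through a window.

Let $k=k_j$ lie in a window. In the channel,

$$\sqrt{2L}\,\psi_j=\sum_{n<k}\big(\alpha_ne^{i\kappa_nx}+\bar\alpha_ne^{-i\kappa_nx}\big)e_n(y)+\sum_{n>k}\big(c_ne^{-\mu_nx}+c_n'e^{-\mu_n(L-x)}\big)e_n(y). \tag{6}$$

Normalization gives $\sum|\alpha_n|^2\le1+o(1)$ and $c_n^2+c_n'^2\le8L\mu_n$. Since $\mu_n\ge Q^{-1/2}$, the second sum is $O(L^{-10})$ for $Q^2/2\le x\le L-Q^2/2$.

We call the state *good* if $k_j$ lies in a window and $\psi_j^2$ has integral at most $Q^3/L$ over the zone $Z=\{x\le2Q^2\}\cup\{x\ge L-2Q^2\}$. By Lemma 2 and (4), all but $o(LK^2)$ states are good.

Let $\chi(x)$ be a cutoff supported in $Z$, with bounded derivative, equal to 1 for $x\le\frac32Q^2$ and for $x\ge L-\frac32Q^2$. The eigenvalue equation gives $\|\nabla(\chi\psi_j)\|^2=k_j^2\|\chi\psi_j\|^2+\|\psi_j\nabla\chi\|^2$. Hence a good state satisfies

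$$\sum_n|\alpha_n|^2=1+O(L^{-1+o(1)}),\qquad\|\chi\Psi_j\|_{H^1(\mathbb R^2)}\le L^{o(1)}. \tag{7}$$

We write $\operatorname{Av}$ for the sum over good states divided by $LK^2$.

Define the vector $a$ by $a_n=\sqrt{\kappa_n/k}\,\alpha_n$, and put $b=\bar a$. These are the flux amplitudes leaving and entering the left end. The corresponding vectors $a',b'$ at the right end are defined in the same way from $\psi_j(L-x,y)$. With $D(k)=\operatorname{diag}(e^{iL\kappa_n(k)})$ we have

$$b'=D(k_j)a,\qquad b=D(k_j)a'. \tag{8}$$

In particular the $n$th entries of all four vectors have the same modulus. We attach the subscript $j$ to them when needed.

**Lemma 3.** *Let $k$ lie in a window $I$, and let $M$ be any matrix with $N$ columns. Then*

$$\sum_{k_j\in I,\ |k_j-k|\le1/L}\|Mb_j\|^2\le C\|M\|_{\rm HS}^2 ,$$

*where HS denotes the Hilbert–Schmidt norm. The same holds for the $b_j'$.*

*Proof.* For $v\in\mathbb C^N$ the function

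$$\Theta(x,y)=\sum_{n<k}v_n\sqrt{\frac k{L\kappa_n}}\;e^{-i\kappa_nx}\,\mathbf 1_{[0,L\kappa_n/k]}(x)\,e_n(y),\qquad\kappa_n=\kappa_n(k),$$

has norm $\|v\|$. We insert (6) and use $\kappa_n(k)-\kappa_n(k_j)=(k-k_j)(k/\kappa_n)(1+O(L^{-1+o(1)}))$. This gives

$$\int\psi_j\bar\Theta=\frac1{\sqrt2}\Big(\int_0^1e^{iL(k-k_j)s}ds\Big)\sum_n\bar v_nb_{j,n}+O(L^{-1+o(1)})\|v\|.$$

The integral in brackets has modulus at least $1/2$, and by (3) only $L^{o(1)}$ indices $j$ occur. Bessel's inequality now proves the lemma for a matrix with one row, and we sum over the rows. The statement for $b_j'$ follows by reflection. ∎

Suppose that a matrix $M_I$ is attached to each window. Covering each window by intervals of length $2/L$, we obtain

$$\operatorname{Av}\|M_Ib_j\|^2\le\frac C{K^2\sqrt L}\sum_I\|M_I\|_{\rm HS}^2\le\frac CK\max_I\|M_I\|_{\rm HS}^2, \tag{9}$$

where $I$ on the left is the window containing $k_j$.

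The ratio $k/\kappa_n$ is constant on a window up to a factor $1+o(1)$, and $\int_n^K(k/\kappa_n)^{3/2}dk\le4K$. The first inequality in (9) therefore controls the nearly closed modes:

$$\operatorname{Av}U_j\le C,\qquad U_j:=\sum_n(k_j/\kappa_n)^{3/2}|b_{j,n}|^2. \tag{10}$$

## 4 The scattering of the modes at the ends

We now describe the effect of an end by a single unitary matrix for each window. In this section $k$ denotes the midpoint of the window. On manifolds with cylindrical ends the scattering matrix is known to quantize the classical scattering map (Christiansen and Uribe 2021). We need only a weak statement of this kind, and we introduce a little absorption to avoid the resonances.

**Lemma 4.** *To each window $I$ one can attach a unitary $N\times N$ matrix $S=S_I$ with the following properties, the last two holding uniformly in $I$.*

(a) $\operatorname{Av}\big(\|a_j-Sb_j\|^2+\|a_j'-Sb_j'\|^2\big)\to0$.

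(b) *For $g\in C[0,1]$, the step function equal to $\sum_l|S_{ln}|^2g(l/k)$ on $(\frac{n-1}N,\frac nN]$ tends to $\mathcal Pg$ in $L^2(0,1)$.*

(c) $\beta:=N^{-1}\sum_{l,n}|S_{ln}|^4\to0$.

*Proof. Step 1: the absorbing problem.* Let $0<\gamma\le1$ and $v\in\mathbb C^N$. We seek $\Phi\in H^1(\mathcal E)$, vanishing on $\partial\mathcal E\setminus\Gamma$, and $w\in\mathbb C^N$, such that

$$\Delta\Phi+(k^2+i\gamma k)\Phi=0. \tag{11}$$

On $\Gamma$ the coefficients $\Phi_n$ of $\Phi$ in the basis $e_n$ are required to satisfy

$$\Phi_n=\sqrt{k/\kappa_n}\,(v_n+w_n),\quad\partial_x\Phi_n=i\sqrt{k\kappa_n}\,(w_n-v_n)\quad(n<k),$$

$$\partial_x\Phi_n=-\mu_n\Phi_n\quad(n>k).$$

After $w$ is eliminated, the quadratic form of this problem is

$$\|\nabla\Phi\|^2-(k^2+i\gamma k)\|\Phi\|^2-i\sum_{n<k}\kappa_n|\Phi_n|^2+\sum_{n>k}\mu_n|\Phi_n|^2 .$$

Its modulus bounds a positive multiple of $\|\Phi\|_{H^1}^2$, so the Lax–Milgram theorem gives a unique solution. We write $w=S_\gamma v$.

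Multiplying (11) by $\bar\Phi$ and taking imaginary and real parts gives

$$\|v\|^2-\|w\|^2=\gamma\|\Phi\|^2,\qquad\|\nabla\Phi\|^2\le k^2\|\Phi\|^2+4k\|v\|^2. \tag{12}$$

So $S_\gamma$ is a contraction. Green's identity for two solutions shows that $S_\gamma^T=S_\gamma$.

*Step 2: the classical limit.* We use the propagation theorem for semiclassical measures (Gérard and Leichtnam 1993, Burq 2002, Galkowski *et al* 2020) in the following local form. Consider Dirichlet solutions of (11) that are bounded in $L^2$ as $k\to\infty$. Their semiclassical measure is carried by unit momenta. Along rays with only transversal reflections at smooth boundary points, it is transported by the billiard flow and attenuated by $e^{-\gamma s}$ after a length $s$.

Fix $\gamma$, and fix $u$ such that almost every ray with this value of $u$ is regular. Let $k\to\infty$ through non-integers, let $n/k\to u$, and let $v$ be the $n$th unit vector. By (12), $\Phi$ is bounded in $L^2(\mathcal E)$. Pass to a subsequence along which $\Phi$ has a semiclassical measure and

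$$\sigma_{k,n}:=\sum_l|(S_\gamma)_{ln}|^2\delta_{l/k}$$

converges to a measure $\sigma$. The mass of $\sigma$ is at most 1.

The modes separate in the rectangle $-1<x<0$. For $l\le(1-\epsilon)k$ we have there

$$\Phi_l(x)=\sqrt{\frac k{\kappa_l}}\Big(v_le^{-i\kappa_lx+\gamma kx/2\kappa_l}+w_le^{i\kappa_lx-\gamma kx/2\kappa_l}\Big)+O_\epsilon\Big(\frac{|v_l|+|w_l|}k\Big).$$

Hence the incoming flux of the semiclassical measure through $\Gamma$ has mass 1, is uniform in $y$, and is shared equally between $\pm u$. On $(0,1)$, the $u'$-marginal of its outgoing flux is at most $\sigma$.

Following the regular rays, we find that $\sigma$ dominates the law of $u'$ weighted by $e^{-\gamma\tau}$. Let $\delta_\gamma(u)$ be the mean of $1-e^{-\gamma\tau}$ over these rays. Then $\sigma$ and $\nu_u$ differ by at most $2\delta_\gamma(u)$ in total variation. Writing $\operatorname{dist}$ for the bounded Lipschitz distance, Fatou's lemma gives

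$$\limsup_{k\to\infty}\int_0^1\operatorname{dist}(\sigma_{k,\lceil uN\rceil},\nu_u)\,du\le2\int_0^1\delta_\gamma(u)\,du .$$

The right side tends to zero with $\gamma$. We can therefore choose $\gamma=\gamma(K)\to0$, with $\gamma\ge1/K$, so slowly that the integral on the left tends to zero uniformly over all windows.

Comparing total masses gives $\operatorname{tr}(1-S_\gamma^*S_\gamma)=o(N)$. Let $S$ be a unitary factor in the polar decomposition of $S_\gamma$. Then

$$\|S-S_\gamma\|_{\rm HS}^2\le\operatorname{tr}(1-S_\gamma^*S_\gamma)=o(N). \tag{13}$$

So the convergence to $\nu_u$ also holds for the columns of $S$, which proves (b). Since $\nu_u$ has no atoms, the average of $\max_l|S_{ln}|^2$ over $n$ tends to zero, which proves (c).

*Step 3: the eigenstates.* Let $k_j\in I$ belong to a good state, and put $\phi=\sqrt{2L}\,\psi_j$. Green's identity gives

$$(k^2+i\gamma k-k_j^2)\int_{\mathcal E}\Phi\phi=\sum_n\big(\Phi_n\partial_x\phi_n-\phi_n\partial_x\Phi_n\big)\big|_{x=0}.$$

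Since $|k-k_j|\le L^{-1/2}$, the open modes contribute

$$2ik\sum_n(v_na_n-w_nb_n)+O(L^{-1/2+o(1)})\|v\|.$$

A closed mode contributes

$$\Phi_n\Big[\big(\mu_n(k)-\mu_n(k_j)\big)\phi_n(0)+2\mu_n(k_j)c_n'e^{-\mu_n(k_j)L}\Big].$$

By (7), (12) and the trace theorem, the norms of $\phi$ and $\Phi$ in $L^2(\Gamma)$ are at most $L^{o(1)}$ and $L^{o(1)}\|v\|$ respectively. So the closed modes contribute $O(L^{-1/2+o(1)})\|v\|$ in total.

The left side of Green's identity is at most $2k\sqrt\gamma\,\|v\|\,\|\phi\|_{L^2(\mathcal E)}$ in modulus. As $v$ is arbitrary and $S_\gamma$ is symmetric,

$$\|a_j-S_\gamma b_j\|\le\sqrt\gamma\,\|\phi\|_{L^2(\mathcal E)}+o(1).$$

By (4), $\operatorname{Av}\|\phi\|_{L^2(\mathcal E)}^2\le C$. By (9) and (13) we may replace $S_\gamma$ by $S$. The right end is treated by reflection, and (a) follows. ∎

## 5 The random phases and the equipartition of the modes

By (8) and Lemma 4(a), the vector $b_j$ is nearly invariant under $(D(k_j)S)^2$. The next lemma shows that the phases in $D$ destroy off-diagonal correlations, although the *same* phases recur at every passage through the channel.

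**Lemma 5.** *Let $S$ be unitary, with $\beta$ defined as in Lemma 4. Let $D=\operatorname{diag}(z_n)$, where the $z_n=e^{i\varphi_n}$ are independent and uniformly distributed, and put $V=DS$. If $H$ is Hermitian with zero diagonal and $\|H\|\le1$, then for every $t\ge1$*

$$\big|\mathbb E\operatorname{tr}(HV^{-t}HV^t)\big|\le C_t\,\beta^{1/4}N .$$

*Proof.* Put $Y_s=S(DS)^s$ and $P=(|S_{nl}|^2)$. The entry $(Y_s)_{nl}$ is a sum over paths with $s$ intermediate indices. In its square, each monomial in the $z$'s arises from at most $(2s)!$ pairs of paths. By orthogonality of the monomials and the Cauchy–Schwarz inequality,

$$\mathbb E|(Y_s)_{nl}|^4\le(2s)!\,\big((P^{s+1})_{nl}\big)^2 .$$

The matrix $P$ is doubly stochastic, so $\|P\|\le1$ and $\|P^{s+1}\|_{\rm HS}^2\le\|P\|_{\rm HS}^2=N\beta$. Consequently

$$\mathbb E\sum_{n,l}|(Y_s)_{nl}|^4\le C_sN\beta,\qquad\mathbb E\sum_n|(Y_s)_{nn}|^2\le C_sN\sqrt\beta. \tag{14}$$

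With $M=Y_{t-1}HY_{t-1}^*$, the trace in question is $\sum_{n\ne l}H_{ln}z_n\bar z_lM_{nl}$. Two integrations by parts give

$$\mathbb E(z_n\bar z_lM_{nl})=\mathbb E\big(z_n\bar z_l\,\partial_{\varphi_n}\partial_{\varphi_l}M_{nl}\big).$$

Each derivative replaces one factor $D^{\pm1}$ of $M$ by a coordinate projection times a phase. Since $n\neq l$, the two derivatives must act on different factors. We thus obtain at most $4t^2$ terms. Up to a phase, each has one of the forms

$$A_{nn}B_{nl}G_{ll},\qquad A_{nl}B_{ln}G_{nl},$$

where $A,B,G$ are the three pieces into which the product $M$ is cut. All three have norm at most 1. Only one contains $H$, and the other two are of the form $Y_s$ or $Y_s^*$ with $s<t$.

We square each term and sum over $n$ and $l$. In a term of the first form, one of the two diagonal entries belongs to some $Y_s$ or $Y_s^*$. Summing $|B_{nl}|^2$ over the other index and using (14) gives the bound $C_tN\sqrt\beta$. In a term of the second form, two of the entries belong to such matrices, and (14) gives the bound $C_tN\beta$. Since $\beta\le1$,

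$$\sum_{n\ne l}|\mathbb E(z_n\bar z_lM_{nl})|^2\le C_tN\sqrt\beta .$$

The lemma follows from the Cauchy–Schwarz inequality and $\|H\|_{\rm HS}^2\le N$. ∎

We can now show that the plane waves making up an individual state are isotropically distributed.

**Theorem 2.** *There are sets $\mathcal J$ of good states, containing a proportion $1-o(1)$ of all states with $k_j\le K$, such that uniformly in $j\in\mathcal J$*

$$\sum_n|\alpha_n|^2h(n/k_j)\longrightarrow\frac2\pi\int_0^{\pi/2}h(\sin\theta)\,d\theta\qquad\text{for every }h\in C[0,1]. \tag{15}$$

*In particular $\max_n|\alpha_n|\to0$.*

*Proof. Step 1: off-diagonal observables.* Attach to each window a Hermitian matrix $H=H_I$ with zero diagonal and norm at most 1. We claim that

$$\operatorname{Av}|(b_j,Hb_j)|^2\to0. \tag{16}$$

Fix an integer $T$ and put $\eta=T^{-3/2}$. For $k\in I$ define

$$W=(D(k)S_I)^2,\qquad H_T=\frac1T\sum_{t=0}^{T-1}W^{-t}HW^t,\qquad F_T=\frac1T\sum_{t=0}^{T-1}W^t .$$

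If $|k-k_j|\le\eta/L$, then

$$|e^{iL\kappa_n(k)}-e^{iL\kappa_n(k_j)}|^2\le\min\big(4,\,C\eta^2k_j^2/\kappa_n^2\big)\le C(\eta k_j/\kappa_n)^{3/2}.$$

Together with (8) this gives $\|Wb_j-b_j\|\le\epsilon_j$, where

$$\epsilon_j=\|a_j-Sb_j\|+\|a_j'-Sb_j'\|+C\eta^{3/4}U_j^{1/2}.$$

By Lemma 4(a) and (10), $\operatorname{Av}\epsilon_j^2\le C\eta^{3/2}+o(1)$.

Since $\|W^tb_j-b_j\|\le t\epsilon_j$, we have

$$|(b_j,Hb_j)|^2\le C\|H_TF_Tb_j\|^2+CT^2\epsilon_j^2 .$$

We average this over those $k\in I$ with $|k-k_j|\le\eta/L$, a set of measure at least $\eta/L$. Summing over the good states in $I$ and applying Lemma 3 at each $k$, we obtain

$$\sum_j|(b_j,Hb_j)|^2\le\frac{CL}\eta\int_I\|H_TF_T\|_{\rm HS}^2\,dk+CT^2\sum_j\epsilon_j^2. \tag{17}$$

The integrand is a trigonometric polynomial in the phases $L\kappa_n(k)$. Its degree is at most $12T$, which is eventually below $d$, and the moduli of its coefficients sum to at most $K^{C_T}$. By (5), its average over $I$ equals its expectation for independent uniform phases, up to $o(1)$.

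Multiplying $D$ by a scalar phase $e^{i\varphi}$ preserves this expectation. It leaves $H_T$ unchanged and multiplies $W^t$ by $e^{2it\varphi}$. Averaging over $\varphi$, and then using Lemma 5 and Lemma 4(c), we get

$$\mathbb E\|H_TF_T\|_{\rm HS}^2=\frac1T\,\mathbb E\|H_T\|_{\rm HS}^2\le\frac N{T^2}+o(N).$$

There are at most $K\sqrt L$ windows, so summing (17) over them yields

$$\limsup\operatorname{Av}|(b_j,Hb_j)|^2\le\frac C{\eta T^2}+CT^2\eta^{3/2}\le CT^{-1/4}.$$

As $T$ is arbitrary, (16) follows.

*Step 2: diagonal observables.* For real $g\in C[0,1]$ let $G=\operatorname{diag}(g(n/k))$, where $k$ is the midpoint of the window. Write $S^*GS=G'+H$, where $G'$ is the diagonal part. Since $|a_n|=|b_n|$, we have $(b,Gb)=(a,Ga)$. Lemma 4(a) and (16) therefore give

$$\operatorname{Av}|(b_j,(G-G')b_j)|\to0 .$$

Let $f\in C[0,1]$ be real with mean zero, and let $\epsilon>0$. By Lemma 1 we can choose $g$ with $\|f-g+\mathcal Pg\|_{L^2}<\epsilon$. By Lemma 4(b), the matrix $\operatorname{diag}(f(n/k))-G+G'$ has squared Hilbert–Schmidt norm at most $(\epsilon^2+o(1))N$. Applying (9) and then letting $\epsilon\to0$, we conclude that

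$$\operatorname{Av}\Big|\sum_nf(n/k_j)\,|b_{j,n}|^2\Big|\to0. \tag{18}$$

*Step 3: from flux to probability.* We have $|\alpha_n|^2=|b_n|^2(1-n^2/k_j^2)^{-1/2}$. The modes with $n/k_j>1-\epsilon$ contribute at most $(2\epsilon)^{1/4}U_j$ to $\sum|\alpha_n|^2$.

Apply (18) to the function $h(u)(1-u^2)^{-1/2}$, cut off continuously near $u=1$ and with its mean subtracted. Removing the cutoff by means of (10) gives

$$\operatorname{Av}\Big|\sum_n|\alpha_n|^2h(n/k_j)-\|b_j\|^2\int_0^1\frac{h(u)\,du}{\sqrt{1-u^2}}\Big|\to0 .$$

Taking $h=1$ and using (7) shows that $\|b_j\|^2\to2/\pi$ in the mean. So (15) holds in the mean for each $h$. Markov's inequality and a diagonal argument over a countable dense set of functions $h$ produce the sets $\mathcal J$. The last assertion holds because the limiting measure has no atoms. ∎

## 6 The wavefunctions and their amplitude distribution

*Proof of Theorem 1.* Let $j\in\mathcal J$, and write $k=k_j$ and $\mathbf X_i=(s_i,t_i)$. First let $Q^2\le x\le L-Q^2$, and suppose that all the displaced points lie in the billiard. By (6),

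$$\Psi_j(\mathbf q+\mathbf X_i/k)=\sqrt{\frac{\mathcal A}{\pi L}}\sum_{n<k}2\operatorname{Re}\big(\alpha_ne^{i\kappa_nx}e^{i\kappa_ns_i/k}\big)\sin(ny+nt_i/k)+O(L^{-9}).$$

The product of $p$ such sums has at most $(2N)^p$ terms, each a bounded multiple of some $e^{i\omega_mx}$ with $|m|\le p$. Average over an $x$-interval of length $\ell\ge\sqrt L$. By Lemma 2, the terms with $m\ne0$ contribute $O(L^{o(1)}/\ell)$ in total.

Up to this error, the average is therefore $\mathbb E\prod_i\xi_i$. Here $\xi_i$ is the sum above with the factors $e^{i\kappa_nx}$ replaced by independent uniform phases.

Each $\xi_i$ is a sum of independent centred terms bounded by $2|\alpha_n|$. The joint cumulants of order $r\ge3$ are thus at most $C_r\sum|\alpha_n|^r$, which tends to zero by Theorem 2. The covariances are

$$\mathbb E\,\xi_a\xi_b=\sum_n|\alpha_n|^2\cos\frac{\kappa_n(s_a-s_b)}k\Big[\cos\frac{n(t_a-t_b)}k-\cos\Big(2ny+\frac{n(t_a+t_b)}k\Big)\Big]. \tag{19}$$

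By (15), the first term in the bracket contributes in the limit

$$\frac2\pi\int_0^{\pi/2}\cos\big((s_a-s_b)\cos\theta\big)\cos\big((t_a-t_b)\sin\theta\big)\,d\theta=J_0(|\mathbf X_a-\mathbf X_b|).$$

The contribution of the second term is bounded. By orthogonality, its mean square over $0<y<\pi$ is at most $\sum|\alpha_n|^4\to0$. The moment–cumulant formula, averaged over any fixed interval of $y$, now gives the right side of (2).

Two regions remain. The values of $y$ for which a displaced point leaves the billiard have measure $O(1/k)$. For them the true product vanishes, while $\mathbb E\prod\xi_i$ is bounded, so they do not affect the limit.

For the zones $x<Q^2$ and $x>L-Q^2$ we use Hölder's inequality, the Sobolev embedding $H^1(\mathbb R^2)\subset L^r(\mathbb R^2)$ for $2\le r<\infty$, and (7). The integral of the product over these zones is at most $L^{o(1)}$, so they contribute $O(L^{-1+o(1)})$ to the average. ∎

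Gaussian laws are determined by their moments. Hence, for uniformly distributed $\mathbf q$, the field $\mathbf X\mapsto\Psi_j(\mathbf q+\mathbf X/k_j)$ converges in finite-dimensional distributions to the Gaussian field with covariance $J_0(|\mathbf X-\mathbf X'|)$. On any fixed disc it has bounded mean square, and it solves the Helmholtz equation with probability $1-o(1)$. Elliptic estimates therefore give convergence in law together with all derivatives on compact sets. This is the local weak convergence of Ingremeau (2021).

In particular, the cumulative amplitude distribution converges uniformly to the Gaussian one. Since the sequence in (1) is arbitrary, we may state this without limits.

**Corollary 1.** *For every $\epsilon>0$ there is a constant $C_\epsilon$ with the following property. If $K\ge C_\epsilon$ and $L\ge K^{C_\epsilon}$, then for all but a fraction $\epsilon$ of the states with $k_j\le K$, the distribution of $\Psi_j$ is within Kolmogorov–Smirnov distance $\epsilon$ of the standard Gaussian.*

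The proof also identifies the leading correction to the four moments examined by Li and Robnik. Put all $\mathbf X_i=0$. The mean and the skewness are then $O(L^{-1+o(1)})$. The fourth power of the $n$th summand of $\xi_i$ has average $\frac94|\alpha_n|^4$. The product of the squares of two different summands has average $|\alpha_n|^2|\alpha_l|^2$. The excess kurtosis of a good state is therefore

$$\langle\Psi_j^4\rangle-3=-\frac34\sum_n|\alpha_n|^4+O(L^{-1+o(1)}).$$

There are fewer than $k_j$ open modes, so $\sum|\alpha_n|^4\ge(1+o(1))/k_j$. In this regime the kurtosis thus approaches its Gaussian value from below, and no faster than $1/k_j$.

## 7 The autocorrelation function

For $p=2$, Theorem 1 shows that the autocorrelation function of an individual state tends to $J_0$ in every direction separately. The case $p=4$ describes what is seen when the averaging region contains only finitely many wavelengths. Let

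$$C_R(\mathbf X;\mathbf q)=\frac1{\pi R^2}\int_{|\mathbf Y|<R}\Psi_j\Big(\mathbf q+\frac{\mathbf Y+\mathbf X/2}{k_j}\Big)\Psi_j\Big(\mathbf q+\frac{\mathbf Y-\mathbf X/2}{k_j}\Big)\,d\mathbf Y .$$

**Corollary 2.** *Fix $R$, and let $j\in\mathcal J$. Then $\langle C_R(\mathbf X;\mathbf q)\rangle\to J_0(|\mathbf X|)$. The covariance over $\mathbf q$ of $C_R(\mathbf X;\mathbf q)$ and $C_R(\mathbf X';\mathbf q)$ tends to*

$$\frac1{(\pi R^2)^2}\iint_{|\mathbf Y|,|\mathbf Y'|<R}\ \sum_\pm J_0(|\mathbf Y-\mathbf Y'+\mathbf X_\pm|)\,J_0(|\mathbf Y-\mathbf Y'-\mathbf X_\pm|)\,d\mathbf Y\,d\mathbf Y',$$

*where $\mathbf X_\pm=(\mathbf X\pm\mathbf X')/2$.*

*Proof.* Integrate (2) with $p=2$ and $p=4$. The integrands are bounded by $\langle\Psi_j^2\rangle$ and $\langle\Psi_j^4\rangle$ respectively, so dominated convergence applies. ∎

This is the formula that Srednicki and Stiernelof (1996) derived from the Gaussian hypothesis. For large $R$ they evaluated it as $\frac{16}{3\pi^2R}\big[J_0(|\mathbf X-\mathbf X'|)+J_0(|\mathbf X+\mathbf X'|)\big]$. In long stadia the hypothesis is no longer needed. A direction dependence of the kind reported by Li and Robnik persists at fixed $R$, and it disappears as $R\to\infty$ without any angular averaging.

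The same argument applies at a straight wall. Take $\mathbf q=(x,0)$, average over $\sqrt L\le x\le L-\sqrt L$, and let the $\mathbf X_i$ lie in the upper half-plane. At $y=0$ both terms of (19) converge by (15). The limiting field is Gaussian with covariance

$$J_0(|\mathbf X-\mathbf X'|)-J_0(|\mathbf X-\tilde{\mathbf X}'|),$$

where $\tilde{\mathbf X}'$ is the mirror image of $\mathbf X'$ in the wall. This is the boundary-adapted random wave of Berry (2002).

## 8 Discussion and conclusions

We have proved, for an explicit deterministic family of chaotic billiards, the properties that Li and Robnik observed numerically. Almost every individual high-lying state has a Gaussian amplitude distribution with the classical variance and the autocorrelation function $J_0$. Beyond this, all its joint moments are those of Berry's random wave, both in the interior and at a straight wall.

The two assumptions of the random wave model have different sources here. The random phases come from the non-resonance of the longitudinal wavenumbers. The isotropy comes from the classical ergodicity, together with the dephasing of Lemma 5. The shape of the ends entered only through Lemma 1 and standard regularity properties. The proof therefore applies to any pair of mirror-image, piecewise smooth Lipschitz ends for which that lemma holds.

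The result has clear limitations. It concerns almost all states, so it says nothing about rare ones such as scars or bouncing ball modes. It gives no rate of convergence. Above all, it requires the length to exceed every power of the wavenumber, because we use the independence of arbitrarily many phases. Berry's conjecture for a fixed stadium, or for the billiard of Li and Robnik, is not settled by this work.
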